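# The mean field limit of the ergodic Nash system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study closed-loop equilibria of $N$-player stochastic differential games on the torus with Lasry–Lions monotone costs. In every dimension we prove that the Nash system converges to the mean field game uniformly in the time horizon, and we construct solutions of the discounted and ergodic Nash systems that converge uniformly as the discount vanishes. For bounded controls in dimension at most three, we prove that every symmetric solution of the ergodic Nash system converges. In that setting this answers a question of Cardaliaguet and Rainer. The proofs do not use a differentiable solution of the master equation.

## 1. Introduction

### Setting

Fix an integer $k>d/2+1$. Let $\|\cdot\|$ be the norm of $H^{-k}(\mathbb T^d)$, which metrizes weak convergence of probability measures. We assume throughout:

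**(H1)** $H(x,p)$ is smooth, $0\le H_{pp}\le C_0I$, and $|H_x|\le C_0(1+|p|)$.

**(H2)** $F(\cdot,m)$ is bounded in every $C^n(\mathbb T^d)$, uniformly in $m$, and
$$\|F(\cdot,m)-F(\cdot,m')\|_{H^k}\le C_0\|m-m'\|,\qquad \langle F(\cdot,m)-F(\cdot,m'),m-m'\rangle\ge0 .$$
The same holds for $G$.

No smallness or strict monotonicity is required. In Theorem 3 only, we also assume that the controls and their costs are bounded:

**(H3)** $|H_p|+|H-p\cdot H_p|\le C_0$.

For example, $|p|^2/2$ satisfies (H1), and $\sqrt{1+|p|^2}$ satisfies (H1) and (H3).

For $\mathbf x\in(\mathbb T^d)^N$ put $m_{\mathbf x}=\frac1N\sum_j\delta_{x_j}$ and $m^i_{\mathbf x}=\frac1{N-1}\sum_{j\ne i}\delta_{x_j}$. The Nash system with discount $r\ge0$ is
$$-\partial_tv^i+rv^i-\Delta v^i+H(x_i,D_iv^i)+\sum_{j\ne i}H_p(x_j,D_jv^j)\cdot D_jv^i=F(x_i,m^i_{\mathbf x}).\tag{1}$$
We consider classical solutions in three cases.

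- *Finite horizon:* $T<\infty$ and $v^i(T,\mathbf x)=G(x_i,m^i_{\mathbf x})$.
- *Discounted:* $T=\infty$, $r>0$, and $v^i$ is independent of $t$.
- *Ergodic:* $T=\infty$, $r=0$, and $v^i(t,\mathbf x)=v^i(\mathbf x)-\lambda t$.

We call the last two cases *stationary*, and set $\lambda=0$ when $r>0$. A solution is *symmetric* if $v^i$ is the same function of $(x_i,m^i_{\mathbf x})$ for every $i$. The equilibrium dynamics are
$$dX^i=-H_p(X^i,D_iv^i(t,X))\,dt+\sqrt2\,dB^i .$$

The mean field game (MFG) system is
$$-\partial_tu+ru-\Delta u+H(x,Du)=F(x,m_t),\qquad \partial_tm-\Delta m-\operatorname{div}(mH_p(x,Du))=0.\tag{2}$$
Its stationary solution is $(\bar u-\bar\lambda t,\bar m)$, with $\bar\lambda=0$ when $r>0$. In the three cases we require, respectively, that $u(T)=G(\cdot,m_T)$, that $u$ is bounded, and that $u(t)+\bar\lambda t\to\bar u$. The master field $U$ is defined by $U(t,x,m_t)=u(t,x)$; Lemma 4 shows that it is well defined.

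### Previous results

Lasry and Lions [11] derived the ergodic MFG from games in which each player observes only her own state. For players who observe each other, convergence on a fixed horizon was proved by Cardaliaguet, Delarue, Lasry and Lions [3] through the master equation, and by Lacker [10] through compactness. Neither argument is uniform in the horizon.

On an infinite horizon, the limit equation has been studied on its own. Cardaliaguet and Porretta [4] solved the discounted master equation on the torus and constructed a weak solution of the ergodic one. Song and Yang [14] obtained classical solutions of the differentiated discounted master equation on $\mathbb R$ under convexity and smallness conditions.

It has remained unclear whether these equations describe $N$-player equilibria in the ergodic regime. Cardaliaguet and Rainer [5] showed that they need not when strategies have memory: a whole interval of symmetric equilibrium payoffs survives as $N\to\infty$, although the MFG equilibrium is unique. They posed the convergence of the ergodic Nash system as an open problem, noting that the method of [3] does not seem to apply. Cohen and Zell [6] also record the problem as open.

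To our knowledge, the only previous uniform-in-time convergence result for the Nash system is that of Redaelli [12], for linear-quadratic games with strongly displacement monotone costs. The nonlinear turnpike theory of Cohen and Zitridis [7] concerns open-loop equilibria.

### New results

Given a solution $(u,m)$ of (2), let
$$\beta_i=H_p(X^i,Du(t,X^i))-H_p(X^i,D_iv^i(t,X))$$
be the difference between player $i$'s equilibrium control and the MFG control.

**Theorem 1 (uniform in time).** Assume (H1)–(H2). There are $r_0,\kappa>0$ and $N_0,C<\infty$ such that, for all $N\ge N_0$, $r\in[0,r_0]$ and $T<\infty$, the solution of (1) satisfies
$$\sup_t\ \operatorname{osc}_{\mathbf x}\big[v^i(t,\mathbf x)-U(t,x_i,m_{\mathbf x})\big]\le \frac{C\log N}{\sqrt N}.\tag{A}$$
Moreover, for every MFG solution, every starting point $X_0=\mathbf x$ and every $t$,
$$\mathbb E\Big[\|m_{X_t}-m_t\|^2+\frac1N\sum_i\int_t^{(t+1)\wedge T}|\beta_i|^2\Big]\le C\Big(\frac1N+e^{-\kappa t}\|m_{\mathbf x}-m_0\|^2\Big).\tag{B}$$

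**Theorem 2 (stationary systems).** Assume (H1)–(H2).

(a) For every $K$ there are $r_0,\kappa,N_0,C$ with the following property. If $N\ge N_0$ and $r\in[0,r_0]$, every symmetric stationary solution with $\operatorname{osc}v^1\le K$ satisfies (A), (B), and
$$\begin{gathered}|\lambda-\bar\lambda|\le \frac C{\sqrt N}\quad(r=0),\qquad |v^i(\mathbf x)-U(x_i,m_{\mathbf x})|\le \frac{C(\log N+r^{-1})}{\sqrt N}\quad (r>0),\\ \operatorname{Ent}(\mu^N\,|\,\bar m^{\otimes N})\le C.\end{gathered}\tag{C}$$
Here $\mu^N$ is the invariant law of $X$ and $\operatorname{Ent}$ is relative entropy.

(b) For some $K$ depending only on the data, such a solution exists for all large $N$ and all $r\in[0,r_0]$.

**Theorem 3 (all symmetric solutions).** Assume (H1)–(H3) and $d\le3$. There are $r_0,\kappa,N_0,C$ such that, for $N\ge N_0$ and $r\in[0,r_0]$, every symmetric stationary solution of (1) satisfies (A), (B) and (C).

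In any dimension, the same holds under (H1)–(H3) for symmetric stationary solutions with $|v^i-v^j|\le K$, with constants depending on $K$.

The rate for $\lambda$ is optimal under these hypotheses. Indeed, $H=0$ and $F=|\int\cos(2\pi y_1)\,m(dy)|$ give $\bar\lambda=0$ and $\lambda\asymp N^{-1/2}$.

We do not treat non-symmetric stationary solutions, and we do not prove their uniqueness for fixed $N$. For unbounded controls or $d\ge4$, we do not exclude further symmetric solutions that violate the stated bounds.

**Plan.** Section 3 proves a Lasry–Lions inequality for the $N$-player game itself. It compares the equilibrium with unilateral deviations through their likelihood ratios, an idea taken from [10]. Symmetry then turns this inequality into an exponential estimate. Sections 4 and 5 deduce Theorems 1 and 2. Sections 6 and 7 prove the oscillation bound needed for Theorem 3.

Unless indicated, constants do not depend on $N$, $T$ or $r\le1$.

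## 2. Preliminaries

**The Nash system for fixed $N$.** System (1) has the form
$$-\partial_tv^i+rv^i-\Delta v^i+q(\mathbf x,Dv)\cdot Dv^i=g^i(\mathbf x,Dv^i),$$
with $|q|\le C_N(1+|Dv|)$ and $|g^i|\le C(1+|Dv^i|^2)$. For such systems, a bound on $\|v\|_\infty$ implies $N$-dependent Hölder bounds on $v$ and $Dv$ (Bensoussan–Frehse [2]; see also [15]). Together with the maximum principle, this gives a unique classical solution on a finite horizon. It is symmetric by uniqueness.

**The MFG system.** By (H1), doubling of variables with a modulus $a(1-e^{-a'|x-y|})$ bounds $Du$ independently of $T$, $r$ and $m$. Schauder estimates then bound $Du$ in every $C^n$. The usual fixed point argument [4, 11] gives a solution from every $m_0$, and a stationary solution. "MFG solution" always means a solution with these bounds.

**Linear decay.** Let $b$ be a drift bounded in every $C^n$, uniformly in time, and let $S_{s,t}$ be the transition operator of $\Delta+b\cdot D$. Write $[g]=\|g-\int g\|_{H^k}$. Doeblin's condition and parabolic regularity give $\omega>0$ such that, for $\mu$ of total mass zero,
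$$[S_{s,t}g]\le Ce^{-\omega(t-s)}[g],\qquad \|S_{s,t}^*\mu\|\le Ce^{-\omega(t-s)}\|\mu\|.\tag{3}$$
For $t-s\ge1$ and every probability measure $m$, they also give
$$\|S^*_{s,t}\mu\|_{L^\infty}\le Ce^{-\omega(t-s)}\|\mu\|,\qquad S^*_{s,t}m\ge c>0.\tag{4}$$

**Convexity.** Put $\mathsf B_x(q,p)=H(x,q)-H(x,p)-H_p(x,p)\cdot(q-p)$. By (H1),
$$\tfrac1{2C_0}|H_p(x,q)-H_p(x,p)|^2\le \mathsf B_x(q,p)\le\tfrac{C_0}2|q-p|^2.\tag{5}$$

The next lemma is a version of the turnpike estimates of [4].

**Lemma 4.** For $r$ small, $U$ is well defined and $|U(t,x,m)-U(t,x,m')|\le C\|m-m'\|$. In particular, $\operatorname{osc}_{x,m}U(t,\cdot,\cdot)\le K_0$, where $K_0$ depends only on the data.

*Proof.* Take two solutions. Put $y=u-u'$, $\mu=m-m'$ and $\mathcal D_t=\int|H_p(x,Du)-H_p(x,Du')|^2dm_t$. Duhamel's formula and (3) give
$$\|\mu_t\|^2\le Ce^{-\omega t}\|\mu_0\|^2+C\int_0^te^{-\omega(t-s)}\mathcal D_s\,ds,$$
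$$[y_t]^2\le Ce^{-\omega(T-t)}\|\mu_T\|^2+C\int_t^Te^{-\omega(s-t)}\|\mu_s\|^2ds,$$
with no terminal term if $T=\infty$.

Let $\varpi_t=e^{-\kappa|t-t_*|}$ with $\kappa\le\omega/2$. Put $\Sigma=\|\mu\|^2+[y]^2$ and $J=\varpi_0\|\mu_0\|^2+\int\varpi\mathcal D$. The two bounds give $\sup\varpi\Sigma+\int\varpi\Sigma\le CJ$.

By monotonicity and (5), $\frac d{dt}\langle y,\mu\rangle\le r\langle y,\mu\rangle-c\mathcal D$, and $\langle y_T,\mu_T\rangle\ge0$ if $T<\infty$. Integrating against $\varpi$ gives
$$J\le C\sqrt{\varpi_0}\,\|\mu_0\|\sqrt J+C(r+\kappa)J.$$
For small $r$ and $\kappa$ we obtain $\Sigma_{t_*}\le Ce^{-\kappa t_*}\|\mu_0\|^2$.

Finally, $|\frac d{dt}\int y-r\int y|\le C\sqrt\Sigma$. In the ergodic case this shows that $u(t)+\bar\lambda t-\bar u$ tends to a constant, so our normalization can be imposed. In all cases, integrating backward from $T$ gives $|\int y_0|\le C\|\mu_0\|$. ∎

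## 3. The energy estimate

Fix a symmetric solution $v$ of (1) and an MFG solution $(u,m)$ with drift $b=-H_p(x,Du)$. On path space, let $\mathbb P$ be the law of the equilibrium started at $\mathbf x$, so that $X^i$ has drift $b+\beta_i$. Let $\mathbb Q$ be the law of independent particles with drift $b$, also started at $\mathbf x$. All statements below apply equally from any later starting time.

Define the following functions of $(t,\mathbf x)$, which we evaluate along $X$:
$$w^i=v^i-u(t,x_i),\qquad W=\frac1N\sum_iw^i,\qquad z^i=w^i-W,\qquad \sigma=|DW|,$$
$$A=\sum_i(z^i)^2,\qquad V=1+N\|m_{\mathbf x}-m_t\|^2,\qquad f_i=F(x_i,m^i_{\mathbf x})-F(x_i,m_t),$$
$$\ell_i=\mathsf B_{x_i}(Du(t,x_i),D_iv^i),\qquad h_i=\mathsf B_{x_i}(D_iv^i,Du(t,x_i)),\qquad \ell=\sum_i\ell_i .$$
Write $\bar\ell=\ell/N$ and $\bar f=\frac1N\sum_i f_i$. Itô's formula and the definitions give
$$dw^i=(rw^i-\ell_i-f_i)\,dt+\sqrt2\,Dw^i\cdot dB,\qquad \ell_i+h_i=-\beta_i\cdot D_iw^i.\tag{6}$$
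Also $|\beta_i|^2\le C\min(\ell_i,h_i)$, $|f_i|\le C\sqrt{V/N}$ and $V\le CN$. If $T<\infty$, then $A_T\le CV_T$.

In this section we assume
$$|v^i-v^j|\le K,\qquad \mathbb E\int_s^{(s+1)\wedge T}\ell_i\,dt\le K\quad\text{from every starting point }(s,\mathbf x).\tag{7}$$
Constants may depend on $K$. In particular $|z^i|\le C$ and $A\le CN$. No bound on $W$ is assumed.

**Proposition 5.** There are $\kappa>0$, $r_0\in(0,\kappa/2]$, $N_0$ and $C$ such that the following holds for $N\ge N_0$ and $r\le r_0$. For $t_*\ge0$ put
$$\varpi_t=e^{-\kappa|t-t_*|},\qquad \mathcal E_t=\sup_{s\le t}\varpi_sA_s+\int_0^t\varpi\,(\ell+V+A)\,ds .$$
Then every bounded stopping time $\tau\le T$ satisfies
$$\mathbb E\,\mathcal E_\tau\le C\,\mathbb E\Big[1+\varpi_0V_0+\varpi_\tau A_\tau1_{\tau<T}+\int_0^\tau\varpi\sigma^2\Big].\tag{8}$$

The proof combines three estimates, one each for $V$, $\ell$ and $A$.

For $V$, apply Itô's formula to $\langle S_{s,t}g,m_{X_s}-m_s\rangle$ and use (3) and $H^k\subset C^1$. This gives
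$$V_t\le Ce^{-\omega t}V_0+C\int_0^te^{-\omega(t-s)}\ell_s\,ds+\mathsf n_t,\qquad \mathsf n_t\ge0,\quad\mathbb E\,\mathsf n_t\le C.\tag{9}$$
The bound on the noise term $\mathsf n_t$ is Itô's isometry, summed over an orthonormal basis of functions $g\in H^k$.

**Lemma 6 (duality).** Let $\eta>0$ be small, $L\ge1$, $rL\le1$ and $N\ge N(\eta,L)$. For every stopping time $\tau\le L\wedge T$,
$$\begin{aligned}\mathbb E\int_0^\tau\ell\le{}&\eta\,\mathbb E\Big[\int_0^\tau V+V_\tau1_{\tau=T}\Big]+C_\eta\mathbb E\Big[V_0+A_\tau1_{\tau<T}+\frac1L\int_0^\tau A\Big]\\&+C_{\eta,L}\mathbb E\Big[1+\int_0^\tau\sigma^2\Big],\end{aligned}$$
where $C_\eta$ does not depend on $L$.

*Proof.* Let $R\ge e^2$, to be chosen later. Let $\hat Z^i$ be the stochastic exponential of $-2^{-1/2}\int\beta_i\cdot dB^i$, stopped at the first time $\tau_i$ at which it equals $R$. This is the likelihood ratio for player $i$ switching to the drift $b$ until $\tau_i$. Put
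$$Z^i_t=\hat Z^i_t1_{t<\tau_i},\quad \bar Z=\frac1N\sum_iZ^i,\quad n_t=\#\{i:\tau_i\le t\},\quad \mathcal D=\mathbb E\int_0^\tau\sum_iZ^ih_i .$$
Let $\varphi(s)=s\log s-s+1$. The drift of $\varphi(\hat Z^i)$ is $\frac14Z^i|\beta_i|^2$. Hence, for all stopping times $\tau'\le\tau$,
$$\mathbb E\sum_i\varphi(\hat Z^i_{\tau'})\le C\mathcal D,\qquad R\,\mathbb E\,n_\tau\le \frac{C\mathcal D}{\log R}.\tag{10}$$

By (6), the drift of $\hat Z^iz^i$ before $\tau_i$ is
$$Z^i\big(h_i+\bar\ell+rz^i-(f_i-\bar f)+\beta_i\cdot D_iW\big).$$
Since $\sum_i z^i_0=0$, we obtain
$$\begin{aligned}\mathcal D+\mathbb E\int_0^\tau\ell={}&\mathbb E\int_0^\tau\sum_iZ^i(f_i-\bar f)+\mathbb E\sum_i\hat Z^i_\tau z^i_{\tau\wedge\tau_i}-r\,\mathbb E\int_0^\tau\sum_iZ^iz^i\\&-\mathbb E\int_0^\tau\sum_iZ^i\beta_i\cdot D_iW+\mathbb E\int_0^\tau(1-\bar Z)\ell .\end{aligned}\tag{11}$$
We bound the five terms in order.

*First term.* Put $\phi_t=F(\cdot,m_{X_t})-F(\cdot,m_t)$ and $\zeta_t=\sum_iZ^i_t(\delta_{X^i_t}-m_t)$. Since $f_i=\phi(X^i)+O(1/N)$, monotonicity gives
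$$\sum_iZ^i(f_i-\bar f)=\langle\phi,\zeta\rangle-N\bar Z\langle\phi,m_X-m\rangle+O(\bar Z)\le\langle\phi,\zeta\rangle+C\bar Z .$$
For $g\in H^k$ put $g_s=S_{s,t}g-\langle g,m_t\rangle$. The process $\hat Z^i_sg_s(X^i_s)$ has no drift before $\tau_i$. So for $t\le\tau$,
$$\zeta_t=S^*_{0,t}\zeta_0+\mathcal M_t-\mathcal J_t,$$
where $\langle g,\mathcal J_t\rangle=R\sum_{\tau_i\le t}g_{\tau_i}(X^i_{\tau_i})$ and
$$\langle g,\mathcal M_t\rangle=\sum_i\int_0^{t\wedge\tau}Z^i\big(\sqrt2\,Dg_s(X^i)-2^{-1/2}g_s(X^i)\beta_i\big)\cdot dB^i .$$
Thus $\|\mathcal J_t\|\le CRn_t$. Since the $B^i$ are independent, $\mathbb E\|\mathcal M_t\|^2\le C(R^2NL+R\mathcal D)$. Using $\|\phi_t\|_{H^k}\le C\sqrt{V_t/N}\le C$ and (3), we get
$$\sum_iZ^i_t(f_i-\bar f)\le\eta V_t+C_\eta\big(e^{-\omega t}V_0+\|\mathcal M_t\|^2/N\big)+CRn_t+C\bar Z_t.\tag{12}$$
Note that $\mathbb E\bar Z_t\le1$.

*Second term.* On $\{\tau=T\}$, the sum equals $\sum_iZ^i_Tz^i_T+O(Rn_T)$. Estimate (12) applies to it, with $G$ in place of $F$.

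On $\{\tau<T\}$, write the sum as $\sum_i(\hat Z^i_\tau-1)z^i_\tau+O(Rn_\tau)$. The convex conjugate of $\varphi$ is $e^s-1$, so for $|z|\le C$,
$$|(Z-1)z|\le\eta\varphi(Z)+C_\eta z^2.\tag{13}$$
By (10), this part contributes at most $C(\eta+1/\log R)\mathcal D+C_\eta\mathbb E[A_\tau1_{\tau<T}]$.

*Third term.* By (10), (13) and $rL\le1$, it is at most $C(\eta+1/\log R)\mathcal D+\frac{C_\eta}L\mathbb E\int_0^\tau A$.

*Fourth term.* Since $Z^i\le R$, it is at most $\eta\mathcal D+C_\eta R\,\mathbb E\int_0^\tau\sigma^2$.

*Fifth term.* We have $(1-\bar Z)\ell=\big(Rn_t-\sum_i(\hat Z^i-1)\big)\bar\ell$. By (7), the conditional expectation of the remaining integral of $\bar\ell$ is at most $CL$ at every stopping time. Therefore
$$\mathbb E\int_0^\tau Rn_t\bar\ell\le CLR\,\mathbb E\,n_\tau,\qquad \mathbb E\Big(\int_0^\tau\bar\ell\Big)^2\le CL^2.$$
The martingales $\hat Z^i$ are orthogonal, so Doob's inequality gives $\mathbb E\sup_{t\le\tau}|\sum_i(\hat Z^i_t-1)|^2\le CR\mathcal D$. The fifth term is thus at most $CL\mathcal D/\log R+\eta\mathcal D+C_\eta L^2R$.

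In total, the coefficient of $\mathcal D$ on the right of (11) is at most
$$C\eta+CL/\log R+C_\eta LR/N.$$
It is below one if $\eta$ is small, $R$ is large given $L$, and then $N$ is large. ∎

The next lemma uses that the equilibrium is symmetric and Markovian.

**Lemma 7 (labels are forgotten).** There is $t_1\ge1$ such that every bounded stopping time $\tau\le T$ satisfies
$$A_0\le\tfrac14\mathbb E[A_{t_1}1_{\tau>t_1}]+C\,\mathbb E\Big[1+A_\tau1_{\tau\le t_1}+\int_0^{\tau\wedge t_1}(\ell+V)\Big].$$

*Proof.* For a family of $\lfloor N/2\rfloor$ disjoint pairs $(i,j)$, let $y_t$ be the vector with entries $z^i_t-z^j_t$. Then $|y_t|^2\le2A_t$. The average of $|y_0|^2$ over all such families is $2\lfloor N/2\rfloor A_0/(N-1)\ge A_0$. Fix a family with $|y_0|^2\ge A_0$. With $\tau'=\tau\wedge t_1$, (6) gives
$$|y_0|^2\le\mathbb E[e^{-r\tau'}y_0\cdot y_{\tau'}]+C\,\mathbb E\int_0^{\tau'}\big(\ell+|y_0|\sqrt V\big).\tag{14}$$

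Let $\epsilon=1/32$. By (4), choose $t_1$ so that under $\mathbb Q$ the density of each $X^i_{t_1}$ with respect to $m_{t_1}$ lies in $[1-\epsilon,1+\epsilon]$. If $t_1\ge T$, the event $\{\tau>t_1\}$ is empty and the next two paragraphs are not needed.

Under $\mathbb Q$, condition on the unordered positions of each pair at time $t_1$, and on the unpaired particle if there is one. By symmetry, exchanging the two positions in a pair changes the sign of its entry of $y_{t_1}$ and leaves the other entries unchanged. So the entries have fixed absolute values and independent signs, whose means are at most $2\epsilon$ in absolute value.

The entries of $y_0$ are bounded. Hoeffding's lemma therefore gives $\theta>0$, depending only on $K$ and the data, such that
$$\mathbb E^{\mathbb Q}e^{\theta\Xi}\le1,\qquad \Xi=y_0\cdot y_{t_1}-2\epsilon|y_0||y_{t_1}|-\epsilon|y_{t_1}|^2 .$$
The law that follows $\mathbb P$ until $\tau'$ and $\mathbb Q$ afterwards has relative entropy $\frac14\mathbb E\int_0^{\tau'}|\beta|^2$ with respect to $\mathbb Q$. The entropy inequality yields
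$$\theta\,\mathbb E[\Xi^+1_{\tau>t_1}]\le\log2+C\,\mathbb E\int_0^{\tau'}\ell .$$

On $\{\tau>t_1\}$, insert $y_0\cdot y_{t_1}\le\Xi^++\epsilon|y_0|^2+4\epsilon A_{t_1}$ in (14). Young's inequality for the other terms finishes the proof. ∎

*Proof of Proposition 5.* Let $\kappa=1/L$ with $L\ge\max(t_1,2/\omega)$, and let $r\le\kappa/2$. Write $\mathcal R$ for the expectation on the right of (8), and put
$$I_\ell=\mathbb E\int_0^\tau\varpi\ell,\qquad I_A=\mathbb E\int_0^\tau\varpi A,\qquad I_V=\mathbb E\Big[\int_0^\tau\varpi V+\varpi_\tau V_\tau1_{\tau=T}\Big].$$
The weight changes by a factor at most $e$ on intervals of length $L$. Estimate (9) gives
$$I_V\le CI_\ell+C_L\mathcal R.$$

Apply Lemma 7 conditionally at time $s$ on $\{\tau>s\}$, and integrate against $\varpi_s\,ds$. Since $e/4<1$ and $A_T\le CV_T$,
$$I_A\le C(I_\ell+I_V)+C_L\mathcal R.$$

For $s>-L$, apply Lemma 6 conditionally on the interval $[s^+,(s+L)\wedge\tau]$, on the event $\{\tau>s^+\}$. Integrating against $L^{-1}\varpi_{s^+}\,ds$ gives
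$$I_\ell\le C(\eta+C_\eta/L)(I_V+I_A)+C_{\eta,L}\mathcal R .$$
Choosing $\eta$ small and then $L$ large, we get $I_\ell+I_V+I_A\le C\mathcal R$.

It remains to bound the supremum. By (6), the drift of $\varpi A$ is at least $2\varpi\sum_i|Dz^i|^2-C\varpi(\ell+V+A)$. Hence $\mathbb E\int_0^\tau\varpi\sum_i|Dz^i|^2\le C\mathcal R$. The martingale part of $\varpi A$ has bracket at most $C\int\varpi^2A\sum_i|Dz^i|^2$. Integrating backward from $\tau$ and using the Burkholder–Davis–Gundy and Young inequalities gives $\mathbb E\sup_{t\le\tau}\varpi_tA_t\le C\mathcal R$. ∎

## 4. Comparison with independent particles

The first lemma says that unlabelled particles, started from a nearly typical configuration, mix in a time independent of $N$. The use of permanents follows Han and Niles-Weed [8].

**Lemma 8.** For every $a_0$ there are $t_0\ge1$ and $a_1>a_0$ such that, if $V_0\le a_0$ and $t_0\le T$, then
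$$\mathbb Q\Big(\sup_{t\le t_0}V_t\ge a_1\Big)\le\frac1{10},\qquad \big|\mathbb Q(X_{t_0}\in S)-m_{t_0}^{\otimes N}(S)\big|\le\frac1{10}$$
for every Borel set $S$ invariant under permutations of $x_2,\dots,x_N$.

*Proof.* Let $g_i$ be the density of $X^i_{t_0}$ with respect to $m_{t_0}$. Put $n=N-1$ and $\bar g=\frac1n\sum_{i\ge2}g_i$. Given $\epsilon\in(0,1/2)$, use (4) to choose $t_0$ so that $|g_i-1|\le\epsilon$ and $|\bar g-1|\le\epsilon/\sqrt n$.

Let $\bar q$ be the symmetrization of $g_2\otimes\dots\otimes g_N$. Then
$$\int\bar q^2\,dm_{t_0}^{\otimes n}=\frac{\operatorname{per}\Gamma}{n!},\qquad \Gamma_{ij}=\int g_ig_j\,dm_{t_0}.$$
With $\mathbf e=n^{-1/2}(1,\dots,1)$ we have $\Gamma/n=\mathbf e\mathbf e^\top+E$, where $E\ge0$, $\operatorname{tr}E\le\epsilon^2$ and $\mathbf e^\top E\mathbf e\le\epsilon^2/n$. For $\xi\perp\mathbf e$, the quadratic form of $\Gamma/n$ at $s\mathbf e+\xi$ is at most $(1+2\epsilon^2/n)s^2+2\epsilon^2|\xi|^2$. So its eigenvalues satisfy
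$$1\le\nu_1\le1+2\epsilon^2/n,\qquad \sum_{j\ge2}\nu_j\le\epsilon^2.$$

Let $\gamma$ be a circular complex Gaussian vector with covariance $\Gamma$. Wick's formula, the arithmetic–geometric mean inequality and diagonalization give
$$\frac{\operatorname{per}\Gamma}{n!}=\frac{\mathbb E\prod_i|\gamma_i|^2}{n!}\le\frac{\mathbb E(|\gamma|^2/n)^n}{n!}=\sum_{|\alpha|=n}\nu^\alpha\le\nu_1^n\prod_{j\ge2}\frac1{1-\nu_j}\le\frac{e^{2\epsilon^2}}{1-\epsilon^2}.$$
Thus $g_1\otimes\bar q$ is within $C\epsilon$ of $1$ in $L^1(m_{t_0}^{\otimes N})$. For small $\epsilon$ this proves the second claim.

For the first, put $\mu=m_X-m$. Under $\mathbb Q$, the drift of $V$ is
$$2N\big(-\|D\mu\|^2+\langle D\mu,b\mu\rangle_{H^{-k}}\big)+O(1)\le CV.$$
So $e^{-Ct}V_t$ is a supermartingale, and we can take $a_1=10a_0e^{Ct_0}$. ∎

The next lemma is a form of the invariance of BMO martingales under a change of measure [9].

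**Lemma 9.** Let $\tau$ be a bounded stopping time. Suppose that
$$\mathbb P\Big(\int_{\tau'}^\tau|\beta|^2\le a\ \Big|\ \mathcal F_{\tau'}\Big)\ge\frac12\quad\text{for all stopping times }\tau'\le\tau .$$
Then there is $c_a>0$ such that every $E\in\mathcal F_\tau$ with $\mathbb Q(E)\ge1/10$ has $\mathbb P(E)\ge c_a$.

*Proof.* By Chebyshev's inequality, with conditional probability at least $1/4$ we have both $\int_{\tau'}^\tau|\beta|^2\le a$ and $|\int_{\tau'}^\tau\beta\cdot dB|\le2\sqrt a$. On this event the conditional density of $\mathbb Q$ with respect to $\mathbb P$ is at least $e^{-\sqrt{2a}-a/4}$. Hence
$$\mathbb Q\Big(\int_{\tau'}^\tau|\beta|^2\le a\ \Big|\ \mathcal F_{\tau'}\Big)\ge c'_a>0.$$
By iteration, $\int_0^\tau|\beta|^2$ has a geometric tail under $\mathbb Q$. So on $\mathcal F_\tau$ we have $\operatorname{Ent}(\mathbb Q|\mathbb P)\le a/(4c_a')$. Conclude with $\mathbb Q(E)\log(1/\mathbb P(E))\le\operatorname{Ent}(\mathbb Q|\mathbb P)+\log2$. ∎

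## 5. Proofs of Theorems 1 and 2

**Proposition 10.** In any of the three cases, let $v$ be symmetric with $\operatorname{osc}v^1(t,\cdot)\le K$ for all $t$. Then (A) and (B) hold for $N\ge N_0$ and $r\le r_0$, with constants depending on $K$.

*Proof.* **Step 1: proof of (B).** Symmetry gives $|v^i-v^j|\le K$. Since $F$ and $H(\cdot,0)$ are bounded, the maximum principle for $v^i$ and for $u$ shows that $e^{-r(t-s)}w^i_t$ stays in an interval of length $C$ for $t\in[s,s+1]$.

By (6), $\mathbb E\int_s^{s+1}\ell_i\le C$ from every starting point. This is (7), and it implies $\mathbb E(\int_s^{s+1}\ell_i)^2\le C$. The martingale in (6) is therefore bounded in $L^2$ on unit intervals, so $\mathbb E\int_s^{s+1}\sigma^2\le C$.

Apply Proposition 5 with $\tau=T$, or let $\tau\to\infty$ in the stationary cases. Together with (9), this gives
$$\mathbb E\Big[V_t+\int_t^{(t+1)\wedge T}\ell\Big]\le C(1+e^{-\kappa t}V_0),\tag{15}$$
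which implies (B).

**Step 2: the equilibrium spreads.** Fix one MFG solution $(\hat u,\hat m)$ and use it as the reference for every starting point. Put $t_N=\kappa^{-1}\log N$. By (15), there is $a_0$ such that $\mathbb P(V_{t_N}\le a_0)\ge1/2$ for all $\mathbf x$. Take $t_0,a_1$ from Lemma 8, put $s_N=t_N+t_0$, and suppose that $s_N\le T$.

Restart at time $t_N$ from a point with $V\le a_0$. Stop when $V$ reaches $a_1$, or at time $s_N$. By (15) and the strong Markov property, Lemma 9 applies with a constant $a$. Combining it with Lemma 8, we get, for every $\mathbf x$,
$$\mathbb P(X_{s_N}\in S)\ge c\tag{16}$$
whenever $S$ is invariant under permutations of $x_2,\dots,x_N$ and $\hat m_{s_N}^{\otimes N}(S)\ge1/2$.

**Step 3: contraction of the oscillation.** Put
$$\mathcal W(t,\mathbf x)=v^1(t,\mathbf x)-U(t,x_1,m_{\mathbf x}),\qquad o(t)=\operatorname{osc}\mathcal W(t,\cdot),$$
and let $\epsilon_N$ denote any constant multiple of $\log N/\sqrt N$. Fix $\mathbf x$ and $t\le s_N\wedge T$. Now use as reference the MFG solution with $m_0=m_{\mathbf x}$. Then $w^1_0=\mathcal W(0,\mathbf x)$, and (15) and Lemma 4 give
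$$\mathbb E\int_0^t\big(\bar\ell+\max_i|f_i|\big)+\mathbb E|w^1_t-\mathcal W(t,X_t)|\le\epsilon_N.\tag{17}$$
Since $\ell_1\ge0$, (6) yields
$$\mathcal W(0,\mathbf x)\ge e^{-rt}\,\mathbb E\,\mathcal W(t,X_t)-\epsilon_N.\tag{18}$$

For an upper bound, let $M=\max\mathcal W(t,\cdot)$ and $\xi_s=w^1_s-e^{-r(t-s)}M$. At each time $s$, all values of $w^i_s$ and $W_s$ lie in a deterministic interval of length $C$. By (6) and (17), $|\mathbb EW_s-e^{-r(t-s)}\mathbb EW_t|\le\epsilon_N$. Since also $|\mathbb EW_t-M|\le C$, we have $|\xi_s|\le C$.

Let $\Phi(\xi)=(e^{C_0\xi}-1)/C_0$. Using $\ell_1\le\frac{C_0}2|Dw^1|^2$ and $\xi\Phi'(\xi)\ge\Phi(\xi)$, we see that the drift of $\Phi(\xi_s)$ is at least $r\Phi(\xi_s)-C|f_1|$. Moreover $\Phi(\xi)\ge\xi$ everywhere, and $\Phi(\xi)\le c\xi$ on $[-C,0]$. Hence
$$\mathcal W(0,\mathbf x)\le e^{-rt}\big(M-c\,\mathbb E[M-\mathcal W(t,X_t)]\big)+\epsilon_N.\tag{19}$$

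Inequalities (18) and (19) give $o(0)\le o(t)+\epsilon_N$. When $t=s_N$, apply (16) to the two sets on which $\mathcal W(s_N,\cdot)$ is at least, or at most, a median under $\hat m_{s_N}^{\otimes N}$. Then (18) and (19) give
$$o(0)\le(1-c)\,o(s_N)+\epsilon_N .$$
These bounds hold from any starting time. On a finite horizon $o(T)\le C/N$, and in the stationary cases $o$ is constant. Both lead to (A). ∎

*Proof of Theorem 1.* Use Proposition 10 with $K=K_0+1$, where $K_0$ comes from Lemma 4. Take $N$ so large that the right side of (A) is at most $1/2$. If $\operatorname{osc}v^1\le K$ on $[t,T]$, then (A) improves this to $\operatorname{osc}v^1\le K_0+\frac12$ on $[t,T]$. The bound holds at $T$, so by continuity it holds on $[0,T]$. ∎

*Proof of Theorem 2(a).* Only (C) remains. With $m_0=m_{\mathbf x}$, (6) and (15) give
$$|W_0-e^{-rt}\mathbb EW_t|\le C\big(1+\min(t,r^{-1})\big)/\sqrt N.$$
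If $r=0$, divide by $t$ and let $t\to\infty$. If $r>0$, let $t\to\infty$ and use (A).

Next use the stationary MFG solution in (B). Integrating over $\mathbf x\sim\mu^N$ and letting $t\to\infty$ gives $\int|\beta|^2d\mu^N\le C$. For $g=d\mu^N/d\bar m^{\otimes N}$, stationarity gives
$$\int|D\log g|^2d\mu^N=\int\beta\cdot D\log g\,d\mu^N .$$
So the left side is at most $C$. Since $\bar m$ is bounded above and below, $\bar m^{\otimes N}$ satisfies a logarithmic Sobolev inequality with a constant independent of $N$. This bounds the entropy. ∎

*Proof of Theorem 2(b).* Work in the Banach space of symmetric $C^1$ families with zero mean. Let $\mathcal Tv$ be the zero-mean solution of $-\Delta\tilde v^i=g^i-\int g^i$, where
$$g^i=F(x_i,m^i_{\mathbf x})-rv^i-H(x_i,D_iv^i)-\sum_{j\ne i}H_p(x_j,D_jv^j)\cdot D_jv^i .$$
The map $\mathcal T$ is continuous and compact. For $\theta\in[0,1]$, a solution of $v=\theta\mathcal Tv$ is, up to an additive constant, a stationary solution for the data $(\theta H,\theta F,\theta r)$. These data satisfy our assumptions uniformly in $\theta$.

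Take $K=K_0+1$, with $K_0$ valid for all $\theta$. For large $N$, Proposition 10 shows that any such solution with $\operatorname{osc}v^1\le K$ has $\operatorname{osc}v^1\le K_0+\frac12$. The constant $\theta\int g^i$ is bounded by the maximum principle, so the fixed-$N$ estimate of Section 2 gives $\|v\|_{C^1}<M_N$ for some $M_N$. No solution therefore lies on the boundary of
$$\{\operatorname{osc}v^1<K,\ \|v\|_{C^1}<M_N\}.$$
The Leray–Schauder theorem gives a solution in this set for $\theta=1$. ∎

## 6. Differences between players when $d\le3$

**Proposition 11.** Assume (H1)–(H3) and $d\le3$. There is $K$ such that, for all large $N$, every symmetric stationary solution satisfies $|v^i-v^j|\le K$.

The idea is that two players who come very close have almost the same value. A nearly extremal value then spreads through the population by close encounters.

We use Aronson's two-sided Gaussian bounds [1] for the fundamental solution of $\partial_t-\Delta-a\cdot D$, where $a$ is bounded and measurable. They have two consequences for particles with independent noises and arbitrary adapted drifts bounded by $C_0$.

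**(i)** Let $I$ be a set of particles, $t\in[1,2]$, and $n_I$ the number of them in a given cube of volume $1/Q$ at time $t$. Then
$$\mathbb Ee^{n_I}\le e^{C|I|/Q},\qquad \mathbb Ee^{-n_I}\le e^{-c|I|/Q}.$$

**(ii)** If two particles lie in the same cube of side $\varrho\le1$, then after time $\varrho^2$ they are within distance $\epsilon$ with conditional probability at least $\pi=c\min(1,\epsilon/\varrho)^d$.

For (i), solve $\partial_s\psi+\Delta\psi+C_0|D\psi|=0$ with terminal value $e^{\pm1_{\rm cube}}$, by smooth approximation. The product $\prod_{i\in I}\psi(s,X^i_s)$ is a supermartingale. The function $\psi$ also solves a linear equation with bounded drift, so Aronson's bounds give $\psi(0,\cdot)\le1+C/Q$ and $\psi(0,\cdot)\le1-c/Q$, respectively. For (ii), use the corresponding minimizing equation for the difference of the two particles.

*Proof of Proposition 11.* Put $y^{ij}=v^i-v^j$ and $K=\max y^{12}=\max|y^{ij}|$. Suppose that $K\to\infty$ along a sequence of solutions with $N\to\infty$. "With high probability" means with probability tending to one along this sequence.

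Let $\mathcal L$ be the generator of $X$. By (H3), $|ry^{ij}-\mathcal Ly^{ij}|\le C$. The maximum principle gives $r|y^{ij}|\le C$, hence $|\mathcal Ly^{ij}|\le C$. The dimension-free bound $\|De^{t\Delta}g\|_\infty\le t^{-1/2}\|g\|_\infty$ and Duhamel's formula give
$$\|Dy^{ij}\|_\infty\le Kt^{-1/2}+C\sqrt t\,\big(1+\sqrt N\|Dy^{ij}\|_\infty\big).$$
Take $t=c/N$. Since $y^{ij}=0$ when $x_i=x_j$, we get $|y^{ij}|\le CK\sqrt N|x_i-x_j|$.

Start $X$ at a maximum point of $y^{12}$, and put $\xi^i=1-y^{i2}(X)/K$. Then $\xi^i\ge0$, $\xi^1_0=0$, the drift of $\xi^i$ is $O(1/K)$, and
$$|\xi^i-\xi^j|\le C\sqrt N\,|X^i-X^j|.\tag{20}$$
Let $\gamma=1/50$.

*Claim.* Let $\delta\to0$ with $\delta\ge K^{-1}+N^{-\gamma}$. Start from any configuration in which $I=\{i:\xi^i_0\le\delta\}$ has size $n\ge1$, and let $n'=\#\{i:\xi^i_2\le\delta^{1/4}\}$. With high probability, uniformly in the configuration, $n'\ge(1-\delta^{1/4})n$. If $n\le2N/3$, then also
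$$n'\ge n+c\min(N,nN^\gamma/\log N).$$

*Proof of the claim.* Call $i\in I$ *active* until $\xi^i$ first exceeds $\sqrt\delta$. By the maximal inequality, each $i$ becomes inactive by time $2$ with probability at most $C\sqrt\delta$. So with high probability at least $(1-\delta^{1/4})n$ particles stay active. This proves the first assertion.

Now let $n\le2N/3$. Divide the torus into $Q\asymp N^{1-\gamma}$ cubes of side $\varrho$. Put $q=\max(n/Q,\log N)$ and $\epsilon=N^{-1/2-\gamma}$, and consider the times $s_l=1+l\varrho^2\in[1,2]$. By (i) and a union bound, with high probability every cube at every time $s_l$ contains at most $C_1q$ particles of $I$ and at least $c_1N/Q$ particles of $I^c$. Set
$$J=\Big\lceil\frac n{2C_1q}\Big\rceil,\qquad \Theta=\frac{c_1JN}{2Q}\ge c\min\Big(N,\frac{nN^\gamma}{\log N}\Big)\ge cn .$$

We mark particles of $I^c$ by the following procedure. Stop at time $s_l$ if the counting bounds fail, if fewer than $n/2$ particles are active, or if at least $\Theta$ particles are marked.

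Otherwise, the active particles occupy at least $J$ cubes, and fewer than $J/2$ cubes have all their $I^c$-particles marked. Choose $\lceil J/2\rceil$ cubes, and in each a pair consisting of an active particle and an unmarked particle of $I^c$. A pair makes a *contact* if its distance at time $s_{l+1}$ is at most $\epsilon$. In that case, mark the second particle if the first is still active.

Each contact either marks a new particle or involves a particle that has just become inactive. So there are at most $\Theta+J+n\le C\Theta$ contacts. By (ii), their expected number is at least $\frac12J\pi\varrho^{-2}\,\mathbb P(\text{never stopped})$. Therefore
$$\mathbb P(\text{never stopped})\le CN^\gamma\varrho^2/\pi .$$
For $d=1,2,3$, the right side is of order $N^{3\gamma-2}$, $N^{5\gamma-1}$ and $N^{17\gamma/3-1/6}$, respectively. All three tend to zero. Hence with high probability at least $\Theta$ particles are marked.

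By (20), a particle has $\xi^i\le C\sqrt\delta$ when it is marked. The conditional probability that it ends with $\xi^i_2>\delta^{1/4}$ is at most $C\delta^{1/4}$. At most $C\Theta$ particles are marked, so with high probability at least $\Theta/2$ of them are counted in $n'$. Since $\Theta\ge cn$, the claim follows.

Iterate the claim, starting from $\delta=K^{-1}+N^{-\gamma}$. After a fixed number of iterations, with high probability more than half of the particles have $\xi^i=o(1)$. The same argument applies to $\tilde\xi^i=1-y^{1i}(X)/K$, for which $\tilde\xi^2_0=0$. So with high probability some $i$ has $\xi^i+\tilde\xi^i=o(1)$. This contradicts $\xi^i+\tilde\xi^i=2-y^{12}(X)/K\ge1$. ∎

## 7. The common value and the proof of Theorem 3

**Proposition 12.** Assume (H1)–(H3), in any dimension. For every $K$ there are $r_0,N_0,C$ such that, for $N\ge N_0$ and $r\le r_0$, every symmetric stationary solution with $|v^i-v^j|\le K$ satisfies $\operatorname{osc}v^1\le C$.

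Theorem 3 follows from Propositions 11 and 12 and Theorem 2(a).

We examine the game near the extreme values of the average payoff, where that payoff cannot fluctuate much. This idea comes from repeated games; see Sannikov and Skrzypacz [13]. Extremality controls the fluctuations only in $L^1$, so we first lower the exponent in Proposition 5.

*Proof.* Use the stationary MFG solution as reference. By (H3), $\ell_i\le C$, so (7) holds and Proposition 5 applies.

**Step 1: an exponent below one.** Put $\mathcal G_t=1+\varpi_0V_0+\int_0^t\varpi\sigma^2$ and $\mathcal S=\mathcal E+\mathcal G$. The process $\mathcal S$ is continuous and nondecreasing, and it dominates $\mathcal G$ and $\varpi A$.

Let $\tau$ be a bounded stopping time and $s>0$. Apply (8) at the minimum of $\tau$ and the first time $\mathcal S\ge s$. For some $C_1\ge1$ this gives
$$\mathbb E[\mathcal S_\tau\wedge s]\le C_1\mathbb E\big[\mathcal G_\tau\wedge s+(\varpi_\tau A_\tau)\wedge s+s1_{\mathcal S_\tau\ge s}\big].$$
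(For $s\le\mathcal S_0$ the inequality is trivial.) Integrating against $p(1-p)s^{p-2}ds$, with $0<p<1$, yields
$$\mathbb E\mathcal S_\tau^p\le C_1\mathbb E\big[\mathcal G_\tau^p+(\varpi_\tau A_\tau)^p\big]+C_1(1-p)\mathbb E\mathcal S^p_\tau .$$
With $p=1-1/(4C_1)\in[3/4,1)$ we obtain
$$\mathbb E\,\mathcal E_\tau^p\le C\,\mathbb E\big[\mathcal G_\tau^p+(\varpi_\tau A_\tau)^p\big].\tag{21}$$

**Step 2: fluctuations near an extremum.** Put $\mathsf W(\mathbf x)=\frac1N\sum_i(v^i(\mathbf x)-\bar u(x_i))$ and $\rho=\sqrt V$. Fix a sign $\pm$ and a constant $\Lambda\ge1$, to be chosen. Define
$$M_\pm=\max\big(\pm\sqrt N\,\mathsf W-\Lambda\rho\big),\qquad \psi=\pm\sqrt N\,\mathsf W-M_\pm,\qquad Y=Y_\pm=\Lambda\rho-\psi\ge0,$$
and $\delta=\delta_\pm=rM_\pm\pm\sqrt N(\lambda-\bar\lambda)$. Write $\delta^+$ and $\delta^-$ for the positive and negative parts of $\delta$. Since $\bar\ell\le C\sqrt{\bar\ell}$, (6) gives
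$$d\psi=(r\psi+\delta+e_t)\,dt\pm\sqrt{2N}\,D\mathsf W\cdot dB,\qquad |e_t|\le C\sqrt{\ell+V}.\tag{22}$$

Start from any point. With $t_N=\kappa^{-1}\log N$, put
$$\mathcal M_t=\pm\sqrt{2N}\int_0^te^{-\kappa s/2}D\mathsf W\cdot dB,\qquad \tau=t_N\wedge\inf\{t:|\mathcal M_t|=N\},\qquad J=\mathbb E|\mathcal M_\tau| .$$
Then $\mathbb P(\tau<t_N)\le J/N$. Since $A\le CN$,
$$\mathbb E(e^{-\kappa\tau}A_\tau)^p\le C(1+N^{p-1}J).$$
Since $2p>1$, the Burkholder–Davis–Gundy and Doob inequalities give
$$\mathbb E\Big(\int_0^\tau e^{-\kappa t}\sigma^2\Big)^p\le CN^{-p}\,\mathbb E|\mathcal M_\tau|^{2p}\le CN^{p-1}J .$$
As $\varpi_t\le e^{\kappa t_*}e^{-\kappa t}$, (21) implies
$$\mathbb E\,\mathcal E_\tau^{1/2}\le Ce^{-\kappa t_*/2}\rho_0+C_{t_*}(1+N^{p-1}J).\tag{23}$$

To bound $J$, apply (22) to $e^{-\kappa t/2}\psi$. Using $\psi\le\Lambda\rho$, $-\psi_0\le Y_0$ and $r\le\kappa/2$, we find
$$\mathcal M_\tau\le Y_0+C\delta^-+\Lambda e^{-\kappa\tau/2}\rho_\tau+C\Lambda\int_0^\tau e^{-\kappa t/2}\sqrt{\ell+V}\,dt .$$
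Now $J=2\,\mathbb E\mathcal M_\tau^+$ and $\mathbb E[e^{-\kappa\tau/2}\rho_\tau]\le C(1+J/\sqrt N)$. The integral is at most $\sqrt{t_N}\,\mathcal E^{1/2}_\tau$ with $t_*=0$. Insert (23). Because $N^{p-1}\sqrt{\log N}\to0$, the terms containing $J$ can be absorbed once $N$ is large given $\Lambda$. Thus
$$J\le C\big(Y_0+\delta^-+\Lambda\rho_0\sqrt{\log N}\big).\tag{24}$$

**Step 3: the extremal point is nearly typical.** Start at a point $\mathbf x_\pm$ where $Y=0$. For stopping times $\tau'\le\tau$, (22) gives
$$\mathbb E[e^{-r\tau'}Y_{\tau'}]+\Lambda\rho_0+\delta\,\mathbb E\int_0^{\tau'}e^{-rs}ds\le\Lambda\,\mathbb E\rho_{\tau'}+C\,\mathbb E\int_0^{\tau'}\sqrt{\ell+V}.\tag{25}$$
Take $\tau'=t\wedge\tau$ and average over $t\in[t_*,t_*+1]$, where $t_*\ge1$. If $\delta\ge0$, then (24) gives $\mathbb P(\tau<t_N)\le1/2$ for large $N$. So for either sign of $\delta$,
$$\Lambda\rho_0+c\,\delta^+\le C_{t_*}\delta^-+(C\Lambda+C_{t_*})\,\mathbb E\,\mathcal E_\tau^{1/2}+C\Lambda J/\sqrt N .$$
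Insert (23) and (24). Choose $t_*$ large, then $\Lambda\ge C_{t_*}$, and then $N$ large. The terms in $\rho_0$ on the right are absorbed, and
$$\rho(\mathbf x_\pm)+\delta^+\le C(1+\delta^-).$$

From now on $\Lambda$ is fixed. The last bound shows that $\delta_\pm\le C$ for both signs. On the other hand,
$$\delta_++\delta_-=r(M_++M_-)\ge-2r\Lambda\min\rho\ge-C,$$
because $\min V\le\int V\,d\bar m^{\otimes N}\le C$. Hence $|\delta_\pm|\le C$, and $V(\mathbf x_\pm)\le a_0$ for some constant $a_0$.

**Step 4: the two extremal regions meet.** Take $t_0,a_1$ from Lemma 8. For a constant $a_2$ to be chosen, put
$$\mathcal O_\pm=\{V<a_1,\ Y_\pm<a_2\}.$$
From any starting point in $\mathcal O_\pm$, (24) gives $N^{p-1}J\to0$ and $\mathbb P(\tau<t_N)\to0$, uniformly in the point. By (23), there is therefore a constant $a$, independent of $a_2$, such that
$$\mathbb P\Big(\int_0^{t_0}|\beta|^2\le a\Big)\ge\frac12$$
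from every such point, once $N$ is large given $a_2$.

Start at $\mathbf x_\pm$. Let $\tau_{\mathcal O}$ be the minimum of $t_0$ and the exit time from $\mathcal O_\pm$. By the strong Markov property, Lemma 9 applies to $\tau_{\mathcal O}$ with this $a$.

Use (25) with $\tau'=\tau\wedge\tau_{\mathcal O}$, together with (23). It gives $\mathbb EY_{\tau'}\le C$, with $C$ independent of $a_2$. Thus
$$\mathbb P(Y_{\tau_{\mathcal O}}\ge a_2)\le C/a_2+\mathbb P(\tau<t_0)<c_a$$
if we choose $a_2$ large and then $N$ large. By Lemma 9, $\mathbb Q(Y_{\tau_{\mathcal O}}\ge a_2)<1/10$. Lemma 8 now gives $\mathbb Q(X_{t_0}\in\mathcal O_\pm)\ge4/5$, and hence $\bar m^{\otimes N}(\mathcal O_\pm)\ge7/10$.

The sets $\mathcal O_+$ and $\mathcal O_-$ therefore intersect. At a common point,
$$M_++M_-=Y_++Y_--2\Lambda\rho\le2a_2 .$$
It follows that
$$\sqrt N\operatorname{osc}\mathsf W\le M_++M_-+2\Lambda\max\rho\le C\sqrt N .$$
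Since $|v^1-\mathsf W|\le K+\operatorname{osc}\bar u$ up to an additive constant, $\operatorname{osc}v^1\le C$. ∎

## References

1. D. G. Aronson, Non-negative solutions of linear parabolic equations, *Ann. Scuola Norm. Sup. Pisa* 22 (1968).
2. A. Bensoussan and J. Frehse, Smooth solutions of systems of quasilinear parabolic equations, *ESAIM Control Optim. Calc. Var.* 8 (2002), 169–193.
3. P. Cardaliaguet, F. Delarue, J.-M. Lasry and P.-L. Lions, *The Master Equation and the Convergence Problem in Mean Field Games*, Ann. of Math. Studies 201, 2019.
4. P. Cardaliaguet and A. Porretta, Long time behavior of the master equation in mean field game theory, *Anal. PDE* 12 (2019).
5. P. Cardaliaguet and C. Rainer, An example of multiple mean field limits in ergodic differential games, *NoDEA* 27 (2020); arXiv:1907.09785.
6. A. Cohen and E. Zell, Asymptotic Nash equilibria of finite-state ergodic Markovian mean field games, arXiv:2404.11695.
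7. A. Cohen and A. Zitridis, Turnpike estimates and limiting behavior for $N$-player differential games under displacement monotonicity, arXiv:2611.31906.
8. Y. Han and J. Niles-Weed, Approximate independence of permutation mixtures, arXiv:2408.09341.
9. N. Kazamaki, *Continuous Exponential Martingales and BMO*, Lecture Notes in Math. 1579, 1994.
10. D. Lacker, On the convergence of closed-loop Nash equilibria to the mean field game limit, *Ann. Appl. Probab.* 30 (2020).
11. J.-M. Lasry and P.-L. Lions, Mean field games, *Japan. J. Math.* 2 (2007).
12. D. F. Redaelli, Long-time and large-population limits of displacement monotone linear-quadratic Nash systems, arXiv:2609.31091.
13. Y. Sannikov and A. Skrzypacz, Impossibility of collusion under imperfect monitoring with flexible production, *Amer. Econ. Rev.* 97 (2007).
14. Y. Song and Z. Yang, Regularity of the value function in discounted infinite-time mean field games, arXiv preprint, March 2026.
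15. H. Xing and G. Žitković, A class of globally solvable Markovian quadratic BSDE systems and applications, *Ann. Probab.* 46 (2018).
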